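\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,titlesec}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\S\,\thesubsection}{.35em}{}[.]
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Roman{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem*{mainremark}{Remark}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\fg}{\mathfrak g}\newcommand{\fk}{\mathfrak k}\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}\newcommand{\fa}{\mathfrak a}\newcommand{\fc}{\mathfrak c}
\newcommand{\rL}{\mathrm L}\newcommand{\rR}{\mathrm R}\newcommand{\rD}{\mathrm D}
\newcommand{\cH}{\mathcal H}\newcommand{\cW}{\mathcal W}
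\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\operatorname{Sym}}\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}\newcommand{\hgt}{\operatorname{ht}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{The Koecher principle for Siegel--Maass forms\\
whose Harish-Chandra modules have no walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\small\noindent\textbf{Abstract:}
Miatello and Wallach conjectured that the growth condition in the definition of an automorphic form is redundant in higher rank. We prove their conjecture for Siegel modular groups of every degree $n\ge2$, for all $K$-types, and for all infinitesimal characters without an integral coordinate. No a priori bound on the growth is assumed. Thus weak Maass forms, which are abundant in degree~$1$, have no counterpart in higher degree unless the infinitesimal character lies on one of countably many explicit hyperplanes. More precisely, a form that is not of moderate growth generates a Harish-Chandra module which contains a submodule with a wall. The proof extends solutions across horospheres by microlocal analysis. At the Klingen cusp we first move the form to a weight that is proportional to the frequency of a Fourier--Jacobi term.
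\\[.35em]
\textsf{\textbf{Koecher principle}} {\tiny$\blacksquare$}
\textsf{\textbf{Siegel--Maass forms}} {\tiny$\blacksquare$}
\textsf{\textbf{Miatello--Wallach conjecture}}\\
\textsf{\textbf{MSC Primary: 11F46}} {\tiny$\blacksquare$}
\textsf{\textbf{MSC Secondary: 11F37, 11F70, 35A27}}}

\bigskip

\noindent
\textsc{Growth} conditions at the cusps are an essential part of the theory of elliptic modular forms. If one drops them, then one obtains the $j$-invariant, Niebur's Poincar\'e series~\cite{Nie73}, and the harmonic weak Maass forms of Bruinier and Funke~\cite{BF04}. Holomorphic Siegel modular forms of degree at least~$2$ behave differently: Koecher~\cite{Koe54} showed that they are automatically bounded at the cusps. Andreotti and Grauert~\cite{AG61} proved that Siegel modular varieties are pseudoconcave, which explains the resulting finiteness geometrically.

Miatello and Wallach~\cite{MW89} constructed automorphic functions of exponential growth on groups of real rank one. They conjectured that for irreducible lattices of higher rank, moderate growth follows from the other conditions on an automorphic form. The conjecture is still quoted as such in~\cite[\S7.3]{arX26}. The closest result for a simple group that we are aware of is due to Miller and Trinh~\cite{MT18}. They show that a spherical eigenfunction for $\mathrm{SL}_3(\ZZ)$ of at most exponential growth, with eigenvalues in general position, has no growing Whittaker functions in its Fourier expansion. Koecher principles are also known for special representations, namely for almost holomorphic Siegel modular forms~\cite{PSS16} and for most quaternionic discrete series~\cite{Nar06,Nar25}. The harmonic weak Siegel--Maass forms of~\cite{Wes15} are allowed to have singularities, and hence lie outside the scope of the conjecture.

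In this paper we treat Siegel modular groups. Let $G=\Sp_n(\RR)\subset\mathrm{GL}_{2n}(\RR)$ with $n\ge2$, let $K\cong\mathrm U(n)$ be its maximal compact subgroup, and let $\Gamma$ be commensurable with $\Sp_n(\ZZ)$. A \emph{weak automorphic form} is a smooth function $f:\Gamma\backslash G\to\CC$ that is finite under $K$ and under the center $\mathcal Z(\fg)$ of the enveloping algebra. It has \emph{moderate growth} if $|f(g)|\le C\|g\|^C$ for some~$C$. Infinitesimal characters correspond to $\lambda\in\CC^n$ up to permutations and signs, where the constant function has $\lambda=(n,\dots,1)$. Our main result is as follows.

\begin{maintheorem}\label{thm:main}
Let $f$ be a weak automorphic form of degree $n\ge2$ with generalized infinitesimal character~$\lambda$. If none of $\lambda_1,\dots,\lambda_n$ is an integer, then $f$ has moderate growth.
\end{maintheorem}

We deduce Theorem~\ref{thm:main} from a statement about $K$-types, which we label by their highest weights $k_1\ge\dots\ge k_n$. We say that a Harish-Chandra module \emph{has a wall} if $k_1$ is bounded below on its $K$-types, or if $k_n$ is bounded above on them. In degree~$2$, these are two of the four kinds of walls in~\cite[Section~4]{BRW16}.

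\begin{maintheorem}\label{thm:walls}
Let $V$ be the Harish-Chandra module generated by a weak automorphic form $f$ of degree $n\ge2$. Each of the following conditions implies that $f$ has moderate growth.
\begin{enumerate}
\item[(1)] No nonzero submodule of $V$ has a wall.
\item[(2)] Every matrix $\zeta$ in the associated variety of $V$ satisfies $\zeta^3=0$.
\end{enumerate}
\end{maintheorem}

\begin{mainremark}
(1) Theorem~\ref{thm:main} applies to all scalar and vector weights, and in particular to joint eigenfunctions on $\Gamma\backslash G/K$. For $\lambda$ as in the theorem, Harish-Chandra's finiteness theorem~\cite{HC68} shows that all eigenfunctions of a given weight form a finite dimensional space.

(2) The second condition of Theorem~\ref{thm:walls} holds, even with $\zeta^2=0$, for almost holomorphic forms and for forms that vanish under Maass' matrix-valued Laplace operator. For example, the growth condition imposed on harmonic Siegel--Maass forms in~\cite{BRR12} holds automatically on Siegel sets.

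(3) We do not prove the conjecture for every $\lambda$. We make no claim about modules that violate both conditions of Theorem~\ref{thm:walls}.
\end{mainremark}

Section~\ref{sec:elliptic} uses the elliptic case to explain which estimate is needed. In Section~\ref{sec:siegel} we relate walls to the Maass operators and to integrality, and we show that in the absence of walls a change of weight can be undone at a controlled cost. Section~\ref{sec:micro} contains a microlocal vanishing criterion, whose hypotheses we verify in Section~\ref{sec:covectors}. In Section~\ref{sec:growth} we extend solutions across horospheres and prove both theorems. Extension by means of a Levi form goes back to Lewy~\cite{Lew56} and, for elliptic systems, to Kashiwara and Kawai~\cite{KK72}. Since our characteristic variety is singular, we prove the criterion that we need directly. The argument uses Sj\"ostrand's method of weighted spaces of holomorphic functions~\cite{Sjo82}, together with the principle, familiar from the inequalities of Tr\`eves~\cite{Tre59}, that a polynomial in creation operators is injective.

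\section{Weak Maass forms of degree 1}\label{sec:elliptic}

Fix an eigenvalue $\frac14-\nu^2$ of the Laplace operator on the upper half plane. Suppose that there were a compact set $\Omega\subset\{y<1\}$ such that all eigenfunctions satisfy
\begin{equation}\label{eq:model}
|f(i)|\le C\sup\nolimits_\Omega|f| .
\end{equation}
Translating and iterating this inequality would bound every periodic eigenfunction by a power of~$y$. But \eqref{eq:model} fails for $\sqrt y\,I_\nu(Ty)e^{iTx}$ as $T\to\infty$. These are the functions that Niebur averages over the modular group.

In degree $n\ge2$ there is a family of horospheres for each direction in the Weyl chamber. We will prove the analogue of~\eqref{eq:model} for all Harish-Chandra modules and all directions but one. The remaining direction belongs to the Klingen parabolic subgroup, where growing Fourier--Jacobi terms take the role of the $I$-Bessel function. It is only there that walls matter.

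\section{Siegel--Maass forms and Harish-Chandra modules}\label{sec:siegel}

\subsection{The symplectic group}
Write $G=SK$, where $S$ consists of the matrices $\mat a*0{{}^{\mathrm t}a^{-1}}\in G$ with $a$ upper triangular with positive diagonal. The logarithm of the diagonal is a homomorphism $H:S\to\fa$. We write $\fg=\fk\oplus\fp$ and $\fs$ for the complexified Lie algebras, a subscript $\RR$ for their real forms, and $X^c$ for conjugation with respect to~$\fg_\RR$. After a unitary Cayley transform,
\[
\fg=\Big\{\mat C A B{-{}^{\mathrm t}C}: A,B\text{ symmetric}\Big\},\qquad
\fg_\RR=\{C^*=-C,\ B=\overline A\}.
\]
The blocks $C$, $A$, and $B$ correspond to $\fk$, $\fp^+$, and $\fp^-$, and $\fa$ is given by $C=0$ and $A=B$ real diagonal. The center of $\fk$ is spanned by $J=\mat100{-1}$. We identify $\fg$ with its dual via $\tr(XY)$, and we set $\langle X,Y\rangle=\tr(XY^*)$. For $X\in\fp$ we have $X^c=X^*$.

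Let $e\in\CC^n$ be the first unit vector and $E=e\,{}^{\mathrm t}e$. The \emph{Klingen direction} is $\eta_0=\mat0EE0\in\fa$. Let $X_0\in\fs_\RR$ generate the translations $Z\mapsto Z+\tau E$ of the Siegel upper half space. Then $\Ad(s)X_0=\exp(\tr(\eta_0H(s)))X_0$ for $s\in S$.

\subsection{Solutions}
Fix a Harish-Chandra module $V$, that is, a $(\fg,K)$-module of finite length. Let $V_0$ be a finite sum of $K$-isotypic components that generates $V$, equipped with a $K$-invariant norm. A \emph{solution} is a $(\fg,K)$-homomorphism $F:V\to C^\infty(G)$, $v\mapsto F_v$. We view $F$ as a function with values in $V_0^*$, so that $|F|$ is right $K$-invariant. Left translates of solutions are solutions. We say that $F$ has \emph{frequency} $T\in\RR$ if $F(\exp(\tau X_0)g)=e^{iT\tau}F(g)$.

Let $\Pi$ be a nonzero polynomial that annihilates the Casimir element on $V$, and let $\Delta$ be the left-invariant Laplacian of~$G$. On a vector $v$ of a single $K$-type, $\Delta$ differs from the Casimir element by a constant $-\kappa^2$, where $\kappa\ge0$ grows at most linearly with the highest weight. Thus $e^{\kappa\sigma}F_v(g)$ is annihilated by the fixed elliptic operator $\Pi(\Delta+\partial_\sigma^2)$ on $G\times\RR$. By analytic elliptic regularity, for each compact neighborhood $U$ of $1$ in $S$ there is a neighborhood $\mathcal U$ of $1$ in $\Sp_n(\CC)$ to which all $F_v(s\,\cdot\,)$ extend holomorphically, with
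\begin{equation}\label{eq:analytic}
\sup\nolimits_{s\mathcal U}|F_v|\le Ce^{\kappa}\sup\nolimits_{sUK}|F_v|\qquad(s\in S).
\end{equation}

\subsection{Modules without walls}
The Maass operators $\rR\in\Sym(\fp^+)$ and $\rL\in\Sym(\fp^-)$ are given by the determinant. They have degree $n$ and shift highest weights by $(2,\dots,2)$ and $-(2,\dots,2)$, respectively.

\begin{lemma}\label{la:walls}
No nonzero submodule of $V$ has a wall if and only if $\rL$ and $\rR$ are injective on~$V$.
\end{lemma}
\begin{proof}
If $k_1$ is bounded below on a submodule, then $\rL$ is locally nilpotent there. Conversely, let $V'\ne0$ be a finite dimensional $K$-stable subspace of $\ker\rL$. As a $K$-module, the submodule that it generates is a quotient of $\Sym(\fp^+)\otimes\big(\Sym(\fp^-)/(\rL)\big)\otimes V'$. The $K$-types of $\Sym(\fp^-)$ are the even ones with $k_1\le0$, each occurring once, so those of the middle factor have $k_1=0$. The first entries of all weights of the other two factors are bounded below. Hence $k_1$ is bounded below on the tensor product (for $n=2$, compare~\cite[Proposition~4.3]{BRW16}). The case of $\rR$ is symmetric.
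\end{proof}

\begin{lemma}\label{la:integral}
If $V$ has generalized infinitesimal character $\lambda$ and no $\lambda_j$ is an integer, then $\rL$ and $\rR$ are injective on~$V$.
\end{lemma}
\begin{proof}
Let $\rD\in\{\rL,\rR\}$ have a kernel on $V$. Then it has a kernel on an irreducible subquotient. By the subrepresentation theorem, it annihilates a $K$-finite vector $\phi\ne0$ in a principal series whose parameter we may take to be~$\lambda$. As $\ker\rD$ is $K$-stable, we can assume that $\phi(1)\neq0$.

In this proof we do not apply the Cayley transform. Let $Q$ be the lower right block of $g\,{}^{\mathrm t}g$, let $\Delta_j$ be its leading principal minors, and set $\Delta^\mu=\prod_j(\Delta_j/\Delta_{j-1})^{\mu_j}$. If $g=sk$, then the first $n$ diagonal entries of $s$ are $(\Delta_{j-1}/\Delta_j)^{1/2}$. By the Gram--Schmidt process, the entries of $k$ are polynomials in those of $g$ and in the $\Delta_j^{\pm1/2}$.

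Continue $\phi$ analytically to $g=\exp X=1+X$, where $X$ is small and lies in that one of $\fp^\pm$ which belongs to~$\rD$. Then $g\,{}^{\mathrm t}g=1+2X$, so that $Q$ is an affine coordinate on this space, and $\rD$ acts as a nonzero multiple of $\det(\partial_Q)$. We obtain a nonzero element in the kernel of $\det(\partial_Q)$ on the space of germs
\[
\Delta^{-\lambda/2}\,\CC\big[Q,\Delta_1^{\pm1/2},\dots,\Delta_n^{\pm1/2}\big].
\]
The Lie algebra of lower triangular matrices acts locally finitely on this space and preserves the kernel. By Lie's theorem the kernel contains an eigenvector. Since the triangular group has an open orbit through $Q=1$, this eigenvector is a multiple of some $\Delta^\mu$ with $\mu\in-\lambda/2+\frac12\ZZ^n$. However, by~\cite[Chapter~VII.1]{FK94},
\[
\det(\partial_Q)\,\Delta^\mu=\prod_{j=1}^n\Big(\mu_j+\frac{n-j}2\Big)\,\Delta^{\mu-(1,\dots,1)},
\]
and no factor vanishes if no $\lambda_j$ is an integer.
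\end{proof}

For a solution $F$ and $\rD\in\{\rL,\rR\}$ we define another function with values in $V_0^*$ by
\[
F^{[N]}_v=N!^{-n}\,F_{\rD^Nv}\qquad(v\in V_0,\ N\ge0).
\]

\begin{proposition}\label{prop:twist}
Assume that $\rL$ and $\rR$ are injective on $V$. For each compact neighborhood $U$ of $1$ in $S$ there is $C$ such that, for all $F$, $N$, and $s\in S$,
\[
|F^{[N]}(s)|\le C^{N+1}\sup\nolimits_{sU}|F|
\qquad\text{and}\qquad
|F(s)|\le C^{N+1}\sup\nolimits_{sU}|F^{[N]}| .
\]
\end{proposition}
\begin{proof}
The first inequality follows from~\eqref{eq:analytic}, Cauchy's estimates, and $(nN)!\le C^NN!^n$. Let $\rD'$ be the other Maass operator. On $\rD^NV_0$ we have $\kappa=O(N+1)$, so the same argument yields
\[
|F_{\rD'^N\rD^Nv}(s)|\le C^{N+1}N!^{2n}\|v\|\sup\nolimits_{sU}|F^{[N]}| .
\]
Since $\rD'^N\rD^N$ preserves each isotypic component of $V_0$, it remains to prove that
\begin{equation}\label{eq:lower}
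\|\rD'^N\rD^Nv\|\ge c^{N+1}N!^{2n}\|v\|
\end{equation}
for $v$ in such a component, with some $c>0$.

By Casselman's theorem, $V$ embeds into a representation induced from a finite dimensional representation of a minimal parabolic subgroup~\cite[Section~4.2]{Wal88}. We use the norm of $L^2(K)$. For $X\in\fp^\pm$ let $a_X(k)$ be the coefficient of $J$ in $\Ad(k)X$ with respect to $\fg=\fs\oplus[\fk,\fk]\oplus\CC J$. If $J\phi=\nu\phi$, and if the $\mathrm{SU}(n)$-types of $\phi$ lie in a fixed finite set, then $X\phi=\nu a_X\phi+O(\|\phi\|)$. Applying this $n$ times gives
\[
\rD\phi=\nu^n\,\rD(a)\,\phi+O\big((1+|\nu|)^{n-1}\|\phi\|\big),
\]
where $\rD(a)(k)$ is the value of the polynomial $\rD$ at the functional $X\mapsto a_X(k)$. The absolute value of $\rD(a)(k)$ is independent of $k$, because $K$ acts on $\rD$ by a character. At $k=1$ the functional is invariant under diagonal sign matrices, so it is represented by a diagonal matrix. Its diagonal entries are nonzero by the case of $\mathrm{SL}_2$. Hence $\rD(a)\ne0$.

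The same holds for $\rD'$. Therefore both operators are bounded below by $c(j+1)^n$ on the isotypic component containing $\rD^jv$, once $j$ is large. For the finitely many remaining $j$ this follows from injectivity. This proves~\eqref{eq:lower}.
\end{proof}

\section{A microlocal vanishing criterion}\label{sec:micro}

In this section $h$ tends to $0$ along a sequence, and $\mathcal B=\{(t,x)\in\RR\times\RR^d: -r\le t\le0,\ |x|\le r\}$. We consider two operators $P_1$ and $P_2$ that are polynomials in $h\partial_t$ and $h\partial_x$, with $P_1$ monic in $h\partial_t$. Their coefficients are square matrices of fixed size, which are holomorphic on a fixed complex neighborhood of $\mathcal B$ and converge there uniformly to scalar functions as $h\to0$. Substituting $\beta$ for $h\partial_t$ and $i\xi$ for $h\partial_x$ in the limit gives the symbols $p_1$ and~$p_2$. Let $u=u_h$ be smooth vector-valued functions on $\mathcal B$ with
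\[
P_1u=P_2u=0 .
\]
We assume that $u$ is \emph{tempered}: its derivatives up to the orders of $P_1$ and $P_2$ are uniformly $e^{o(1/h)}$.

For $\alpha=(x_\alpha,\xi_\alpha)\in\RR^{2d}$ let $\varphi_\alpha$ be the $L^2$-normalized multiple of $\exp\big(i\xi_\alpha\cdot x/h-|x-x_\alpha|^2/2h\big)$. Let $\chi$ be a cutoff function with small support that equals $1$ near $x=0$. We call $u$ \emph{negligible at} $\xi_0\in\RR^d$ if, for some $c>0$,
\[
\langle\chi u(t,\cdot\,),\varphi_\alpha\rangle=O(e^{-c/h})
\]
uniformly for $t\le0$ near $0$ and $\alpha$ near $(0,\xi_0)$. This property does not depend on $\chi$. Nor does it change if $|x|^2$ is replaced by another complex quadratic form with positive definite real part. Indeed, each such family of Gaussians resolves the identity, and the inner products between two families are $O(e^{-c|\alpha-\alpha'|^2/h})$.

We identify linear forms in $(x,\xi-\xi_0)$ with the corresponding first order operators.

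\begin{proposition}\label{prop:micro}
Assume that $p_1$ is a power of $\beta^2-\beta_+(t,x,\xi)^2$, where $\beta_+$ is holomorphic near $(0,0,\xi_0)$ and has positive real part. Let $p(x,\xi)$ be the value of $p_2$ at $t=0$ and $\beta=\beta_+$. Assume that the lowest homogeneous term of $p$ at $(0,\xi_0)$ is $q(z_1,\dots,z_k,\sigma_1,\dots,\sigma_l)$, where $q$ is a homogeneous polynomial with $q(\,\cdot\,,0)\not\equiv0$, and where the $z_i$ and $\sigma_j$ are pairwise commuting linear forms with
\[
[z_i^*,z_j]=h\delta_{ij},\qquad[z_i^*,\sigma_j]=[\sigma_i^*,\sigma_j]=0 .
\]
Then $u$ is negligible at $\xi_0$.
\end{proposition}

\begin{proof}
\emph{The transform.} Let $m\ge0$ be the degree of $q$, and regard $q$ as a polynomial on $\CC^d\times\CC^l$. Choose a unit vector $z^0\in\CC^d$ with $q(z^0,0)\ne0$. Choose $0<\theta<1$ such that $|q(z,\sigma)|$ has a positive lower bound when $|\sigma|\le\theta$ and $z$ is within $\theta$ of the circle $\{e^{i\psi}z^0\}$.

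The real and imaginary parts of the $\sigma_j$ commute with each other and with all $z_i$ and $z_i^*$. Hence there are real linear symplectic coordinates $(x',\xi')$ centered at $(0,\xi_0)$ in which $z_j=(x'_j-i\xi'_j)/\sqrt2$ for $j\le k$, and in which $\sigma$ is a function of $\xi'_{k+1},\dots,\xi'_d$. Define $z_j$ by the same formula for $j>k$, and put $w_j=(x'_j+i\xi'_j)/\sqrt2$. A symplectic dilation of the last $d-k$ pairs of coordinates achieves
\begin{equation}\label{eq:sigma}
|\sigma|\le\tfrac16\theta^2(|z|+|w|)\qquad\text{on }\CC^{2d}.
\end{equation}

Let $\varphi$ be the normalized Gaussian annihilated by all $z_j^*$. The associated Bargmann transform $\mathcal Tf(z)$ is the inner product of $f$ with the phase space translate of $\varphi$ to the real point with coordinate~$z$, scaled to be entire in $z$. It satisfies $|\mathcal Tf(z)|\le\|f\|e^{|z|^2/2h}$, and it turns $z_j$ into multiplication by $z_j$ and $w_j$ into $h\partial_{z_j}$. Put $\Phi(t,z)=\mathcal T(\chi u(t,\cdot\,))(z)$.

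Let $\rho>0$ be small in terms of all the preceding choices. We claim that $\Phi=O(e^{-c/h})$ near $(0,z^\flat)$ for each point $z^\flat$ of the circle $\{\rho e^{i\psi}z^0\}$. The maximum principle on lines parallel to $z^0$ then gives such a bound near $(0,0)$, which proves the proposition.

\emph{A point of contact.} If the claim fails, then along a subsequence $|\Phi|\ge e^{-o(1/h)}$ at points that tend to $(0,z^\flat)$. Let $(t_h,z_h)\in[-r,0]\times\CC^d$ maximize
\[
h\log|\Phi(t,z)|-\tfrac12|z|^2-\theta^{-2}|z-z^\flat|^2-t^2 .
\]
The maximum is at least $-\rho^2/2-o(1)$, while the first two terms add up to at most $o(1)$. We may therefore assume that $(t_h,z_h)\to(t_*,z_*)$ with $|t_*|\le\rho$ and $|z_*-z^\flat|\le\theta\rho$. Put $\Phi_h=|\Phi(t_h,z_h)|$ and $w_h=\overline{z_h}+2\theta^{-2}(\overline{z_h}-\overline{z^\flat})$. Then
\begin{align}
\Phi_h&\ge\exp\big((|z_h|^2-\rho^2-o(1))/2h\big),\label{eq:big}\\
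\big|\Phi(t,z)\,e^{-w_h\cdot(z-z_h)/h}\big|&\le\Phi_h\exp\big((t^2-t_h^2+(\tfrac12+\theta^{-2})|z-z_h|^2)/h\big).\label{eq:contact}
\end{align}
Let $(x_h,\xi_h)\in\CC^{2d}$ be the point with coordinates $(z_h,w_h)$, and let $(x_*,\xi_*)$ be its limit. At this limit $|z|+|w|\le6\rho/\theta$, so that $|\sigma|\le\theta\rho$ by~\eqref{eq:sigma}. Consequently,
\begin{equation}\label{eq:nonzero}
|p(x_*,\xi_*)|\ge c\rho^m-C\rho^{m+1}>0 .
\end{equation}

\emph{Freezing the coefficients.} Let $A=a(t,x;h)(h\partial_x)^\gamma$, where $a$ is a coefficient of the kind allowed above, with limit $a_0$. We show that, uniformly for $t-t_h=O(h)$,
\begin{equation}\label{eq:freeze}
\mathcal T(\chi Au(t,\cdot\,))(z_h)=a_0(t_*,x_*)(i\xi_*)^\gamma\,\Phi(t,z_h)+o(\Phi_h).
\end{equation}
Under $\mathcal T$, the components of $x-x_h$ and $h\partial_x-i\xi_h$ become linear combinations of those of $z-z_h$ and $h\partial_z-w_h$. A product of $j\ge1$ such operators, applied to $\Phi$ and evaluated at $z_h$, is $O\big((Cjh)^{j/2}\Phi_h\big)$. This follows from~\eqref{eq:contact} and Cauchy's estimates on the ball of radius $\sqrt{jh}$, which we shrink by $\sqrt{h/j}$ for each factor.

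Expand $a$ around $x_h$ to order $\lfloor\epsilon/h\rfloor$, where $\epsilon>0$ is small and independent of $\rho$. By the last estimate, the terms of positive order contribute $O(\sqrt h\,\Phi_h)$. The remainder is $O(2^{-\epsilon/h})$ on the support of~$\chi$. Its contribution and that of the derivatives of $\chi$ are $O(e^{(|z_h|^2/2-c)/h})$, with $c>0$ independent of $\rho$. For small $\rho$ this is $o(\Phi_h)$ by~\eqref{eq:big}, and \eqref{eq:freeze} follows.

\emph{The limit equations.} Write $P_i=\sum_j(h\partial_t)^jA_{ij}$ with operators $A_{ij}$ in the $x$-variables, and put $g_h(\tau)=\Phi(t_h+h\tau,z_h)/\Phi_h$. By~\eqref{eq:freeze},
\[
\sum\nolimits_j\partial_\tau^j\big(a_{ij}g_h+o(1)\big)=0\qquad(i=1,2),
\]
where $\sum_ja_{ij}\beta^j$ is the value of $p_i$ at $(t_*,x_*,\xi_*)$, and the errors tend to zero locally uniformly. For $i=1$ the top term is a derivative of $g_h$ without error. The $g_h$ are locally bounded by~\eqref{eq:contact}, so integrating this equation shows that they are locally uniformly Lipschitz. A subsequence converges to a solution $g$ of both equations with constant coefficients, which satisfies $|g(0)|=1$ and $|g(\tau)|\le e^{2t_*\tau}$.

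By the first equation, $g$ is an exponential polynomial with exponents $\pm\beta_+$, and $\Re\beta_+>2|t_*|$ for small~$\rho$. Thus the bound on $g$ cannot hold on all of $\RR$. It follows that $t_h=O(h)$ and $t_*=0$. Since $g$ is then bounded for $\tau\le0$, only the exponent $\beta_+$ occurs. The second equation now gives $p(x_*,\xi_*)=0$, which contradicts~\eqref{eq:nonzero}.
\end{proof}

\section{Characteristic covectors on horospheres}\label{sec:covectors}

\subsection{The Levi form}
Let $\eta\ne0$ lie in the closed positive chamber of $\fa$. Put $b(s)=b_\eta(s)=\tr(\eta H(s))$, and let $\fs^0$ be the complexified Lie algebra of $\ker b$. Near $1\in S$ we use the coordinates $s=\exp(x)\exp(t\eta/|\eta|^2)$ with $x\in\fs^0_\RR\cong\RR^d$. Then $t=b(s)$, and the cusp lies in the direction of increasing~$t$.

We apply Proposition~\ref{prop:micro} to sequences $u=F^{[N]}|_S$, where $F$ and $N$ depend on~$h$ and $hN$ converges. Put $\delta=\lim hN$ if $\rD=\rR$, and $\delta=-\lim hN$ if $\rD=\rL$. For $X\in\fk$, the action of $hX$ on $\rD^NV_0$, transported to $V_0$, converges to the scalar $\delta\tr(JX)$. Since $U(\fg)=U(\fs)U(\fk)$, an element of $U(\fg)$ that annihilates $V$ yields an equation for $u$ as in Section~\ref{sec:micro}. Its symbol is the principal symbol of that element at $\zeta\in\delta J+\fp$, where $\tr(\zeta X)$ is the symbol of the left-invariant vector field $hX$ for $X\in\fs$.

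Because $V$ is $\mathcal Z(\fg)$-finite, a power of each polynomial
\begin{equation}\label{eq:list}
\tr(\zeta^{2j}),\qquad1\le j\le2n,
\end{equation}
is such a symbol. We take $P_1$ to belong to $\tr(\zeta^2)$. If $N=0$ and $V$ satisfies condition~(2) of Theorem~\ref{thm:walls}, then we add the entries of $\zeta^3$ to the list~\eqref{eq:list}. A power of each entry annihilates the graded module of $V$ for the filtration generated by $V_0$, and is therefore also the symbol of an equation for~$u$.

A \emph{covector of weight} $\delta\in\RR$ is a matrix
\[
\zeta=\delta J+\beta\eta+i\xi\quad\text{with}\quad
\beta>0,\quad\xi\in\fp_\RR,\quad\xi\perp\eta,\quad
\tr(\zeta^2)=2n\delta^2+\beta^2|\eta|^2-|\xi|^2=0 .
\]
It corresponds to the point $\xi_0\in\RR^d$ with $\zeta|_{\fs^0}=i\xi_0$ and to the root $\beta_+=\beta$. Each $\xi_0$ determines $\xi$, and it comes from a covector as soon as $|\xi|^2>2n\delta^2$. Note that $\zeta+\zeta^c=2\beta\eta$. Set
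\[
\fc(\zeta)=\{W\in\fg:[\zeta,W]=0,\ \tr(\eta W)=0\},\qquad
\zeta^\perp=\{v\in\fp:\tr(\zeta v)=0\}.
\]
For $W=W_\fk+W_\fp\in\fc(\zeta)$ there is a unique $w\in\fs^0$ with $w-W\in\fk$. The \emph{Levi form} is the Hermitian form $\cH(W)=\tr(\zeta[w,w^c])$.

\begin{lemma}\label{la:levi}
For $W,W'\in\fc(\zeta)$ we have $\tr(\zeta[w,w'])=0$ and
\begin{equation}\label{eq:levi}
\cH(W)=2\beta\,\big\langle\,|\ad\eta|\,W_\fp-[\eta,W_\fk],\,W_\fp\big\rangle .
\end{equation}
\end{lemma}
\begin{proof}
Put $Y=w-W$ and $Y'=w'-W'$. Since $\zeta$ vanishes on $[\fk,\fk]$, we have $\tr(\zeta[w,w'])=\tr(\zeta[Y,Y'])=0$ and $\cH(W)=\tr(\zeta[Y,W^c])$. Now $W^c$ commutes with $2\beta\eta-\zeta$, so $\cH(W)=2\beta\tr(\eta[Y,W^c])=2\beta\langle[\eta,Y],W_\fp\rangle$. Let $\vartheta$ be the Cartan involution. If $W_\fp=X-\vartheta X$ with a positive restricted root vector $X$, then $w=2X$ and $w-W_\fp=X+\vartheta X$. If $W_\fp$ lies in the span of $\fa$, then $w=W_\fp$. By linearity, $[\eta,w-W_\fp]=|\ad\eta|\,W_\fp$ in general.
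\end{proof}

\begin{definition}\label{def:good}
A covector $\zeta$ is \emph{good} if there are a polynomial in the list~\eqref{eq:list} and a subspace $\cW\subseteq\fc(\zeta)$ with the following properties. Here $q$ denotes the lowest homogeneous term at $\zeta$ of the restriction of that polynomial to the quadric $\tr(\zeta^2)=0$ in $\delta J+\fp$. It is a function on the tangent space $\zeta^\perp$.
\begin{enumerate}
\item[(1)] We have $\cH\ge0$ on $\cW$, and $q(v)$ is a polynomial in the forms $\tr(Wv)$ with $W\in\cW$.
\item[(2)] There is $v\in\zeta^\perp$ with $q(v)\ne0$ such that $\tr(Wv)=0$ whenever $W\in\cW$ and $\cH(W)=0$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{la:good}
A tempered sequence $u=F^{[N]}|_S$ is negligible at each $\xi_0$ that corresponds to a good covector of weight~$\delta$.
\end{lemma}
\begin{proof}
For $w\in\fs^0$ let $\ell_w$ be the linear part at $(0,\xi_0)$ of the symbol of $hw$ on $\{t=0\}$. Then $\ell_w^*=-\ell_{w^c}$ and $[\ell_w,\ell_{w'}]=h\tr(\zeta[w,w'])$. By Lemma~\ref{la:levi}, the forms that come from $\cW$ commute, and $[\ell_w^*,\ell_w]=h\cH(W)$. Take $\sigma_j$ from a basis of the null space of $\cH$ on $\cW$, and $z_i$ from an orthonormal basis of a complement. Since $\tr(Wv)=\tr(wv)$ for $v\in\fp$, the hypotheses of Proposition~\ref{prop:micro} hold with a power of~$q$.
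\end{proof}

Goodness is invariant under positive scaling. A covector that is not nilpotent is good, since we can take $\cW=0$ and a polynomial that does not vanish at it.

\subsection{Covectors of weight zero}
Put $\zeta^+=\mat0E00$ and $\zeta^-=\mat00E0$. These are covectors for $\eta_0$. The numbers $\tr(\zeta^\pm X_0)$ are nonzero, purely imaginary, and opposite to each other.

\begin{proposition}\label{prop:zero}
Every covector $\zeta$ of weight $0$ is good, unless $\eta$ is a multiple of $\eta_0$ and $\zeta$ is a multiple of~$\zeta^\pm$. Under condition~(2) of Theorem~\ref{thm:walls} there is no exception.
\end{proposition}
\begin{proof}
Let $\cW=\fc(\zeta)\cap\fp$. By~\eqref{eq:levi}, $\cH\ge0$ on $\cW$. Its null space $\cW_0$ consists of the elements that commute with $\eta$, or equivalently with $\zeta^*$. We may assume that $\zeta^j=0\ne\zeta^{j-1}$ for some $j\ge2$. Then $\tr((\zeta+v)^{2j})=jq(v)+O(|v|^3)$, where
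\[
q(v)=\tr(\Psi(v)v),\qquad\Psi(v)=\zeta^{j-1}v\zeta^{j-1}\in\fp .
\]
Each $\Psi(v)$ commutes with $\zeta$, and so it lies in $\cW+\CC\zeta$. Thus $q|_{\zeta^\perp}$ has the form required in Definition~\ref{def:good}(1). The space $\cW_0$ is stable under $*$, so the trace form is nondegenerate on it. Moreover $\cW_0\subseteq\zeta^\perp\cap\ker\Psi$. Hence Definition~\ref{def:good}(2) holds as soon as $q$ does not vanish on~$\zeta^\perp$.

Suppose that it vanishes there. Under $\fg\cong\Sym^2\CC^{2n}$, the image of $\Psi$ is $\Sym^2I^+\oplus\Sym^2I^-\ne0$, where $I^\pm$ are the eigenspaces of $J$ in the image of $\zeta^{j-1}$. As $\Psi$ is symmetric for the trace form, $q$ is nonzero and of the same rank as $\Psi$. It is divisible by $\tr(\zeta v)$. Therefore $\Psi$ has rank at most $2$, and its image contains~$\zeta$. It follows that $\zeta^2=0$ and $\dim I^\pm\le1$.

If $\zeta$ has rank $2$, then its components $\zeta_\pm\in\fp^\pm$ have rank $1$, and $q(v)=\tr(\zeta_+v)^2+\tr(\zeta_-v)^2$ is not divisible by $\tr(\zeta v)$. So $\zeta$ has rank~$1$ and lies in $\fp^+$ or $\fp^-$. The relation $\zeta+\zeta^*=2\beta\eta$ now shows that we are in the exceptional case.

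Finally, the lower left block of $\mat0AB0^3$ is $BAB$. At $\zeta^+$ the lowest term of its $(2,2)$ entry is $B_{12}^2$. The form $B_{12}$ is the trace pairing with an element of $\fp^+\cap\fc(\zeta^+)$ that does not commute with $\eta_0$. Hence $\zeta^+$ is good if the entries of $\zeta^3$ are available, and so is $\zeta^-$.
\end{proof}

\subsection{Covectors of small nonzero weight}
The two exceptions disappear if the weight is perturbed in the correct direction.

\begin{proposition}\label{prop:small}
Let $\eta=\eta_0$, and prescribe a sign for $\Im\tr(\zeta X_0)$. There are a sign for $\delta$ and a number $\delta_0>0$ such that every covector with these two signs and with $0<|\delta|\le\delta_0\beta$ is good.
\end{proposition}
\begin{proof}
We normalize $\beta=\frac12$. Then
\[
\zeta=\mat\delta AB{-\delta},\qquad B=E-\overline A,\qquad
\zeta^2=\mat M00{{}^{\mathrm t}M},\qquad M=\delta^2+AB .
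\]

\emph{Reduction to a neighborhood of $\zeta^+$.} Consider a sequence of covectors that are not good, with $\delta\to0$. It is bounded and consists of nilpotent matrices. Let $\zeta'$ be a limit point.

Suppose that $\zeta'^3\ne0$. Then $W=\zeta'^3-\tr(\eta\zeta'^3)\zeta'$ is a nonzero nilpotent element of $\fc(\zeta')\cap\fp$. It does not commute with $\zeta'^*$, for otherwise it would be normal. Thus $\cH(W)>0$. This inequality persists for nearby covectors, which are therefore good for the polynomial $\tr(\zeta^4)$. We conclude that $\zeta'^3=0$.

The kernel of $\zeta'$ is isotropic for the Hermitian form $\eta=\zeta'+\zeta'^*$, which has one positive and one negative eigenvalue. Hence $\ker\zeta'\cap\ker\zeta'^*$ has codimension at most one in $\ker\zeta'$. It is orthogonal to the image of $\zeta'$, so $\zeta'$ has a single nontrivial Jordan block. In the symplectic Lie algebra such a block has even size. Thus $\zeta'$ has rank one, and $\zeta'=\zeta^\pm$.

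The prescribed sign determines which of the two occurs. Conjugation by $\mat0110$ exchanges them, reverses the sign of $\delta$, and preserves $\eta$ and formula~\eqref{eq:levi}. It therefore suffices to show that a nilpotent covector near $\zeta^+$ with $\delta<0$ is good.

\emph{A formula for the Levi form.} Suppose that $W\in\fc(\zeta)$ has the shape $\zeta\mat Y00{{}^{\mathrm t}Y}$ for an $n\times n$ matrix $Y$. Its off-diagonal blocks are $A\,{}^{\mathrm t}Y=YA$ and $BY$, and its upper left block is $\delta Y$. Put
\[
y=Ye,\qquad y'={}^{\mathrm t}Ye,\qquad f=Ay'=YAe .
\]
Since $W\perp\eta$, formula~\eqref{eq:levi} reads
$\frac12\cH(W)=|f|^2+|By|^2+\delta\langle y,f\rangle-\delta\langle y',By\rangle$.
We have $B^*y'=(E-A)y'=y_1e-f$, where $y_1$ is the first entry of $y$. Hence
\begin{equation}\label{eq:identity}
\tfrac12\cH(W)=|f|^2+|By|^2+2\delta\Re\langle y,f\rangle-\delta|y_1|^2 .
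\end{equation}
Write $Ae=a_1e+a$ with $a\perp e$. Then $a_1$ is close to $1$, the vector $a$ is small, and
\[
M-M^*=(a_1-\overline{a_1})E+a\,{}^{\mathrm t}e-e\,a^* .
\]
From $\tr M=0$ we see that $a_1$ is real. From $\tr M^2=0$ we then obtain $2|M|^2=|M-M^*|^2=2|a|^2$ for the Hilbert--Schmidt norm.

\emph{The case $a\ne0$.} Let $W=\zeta^3-c\zeta$ with $c=\tr(\eta\zeta^3)$. The linear term of $\tr(\zeta^4)$ on $\zeta^\perp$ is $4\tr(Wv)$, so it suffices to prove that $\cH(W)>0$. Here $Y=M-c=O(|a|)$. The equation $f=a_1y+Ya$ shows that $|y|\le C(|f|+|a|^2)$. Using $M^*e=Me-a$, its first entry becomes
\[
f_1=a_1y_1+y^*a-|a|^2 .
\]
As $a$ is small, these two facts imply $|a|^2+|y|\le C'(|f|+|y_1|)$. In particular, $(f,y_1)\ne0$. For small $\delta<0$ we deduce from~\eqref{eq:identity} that
\[
\tfrac12\cH(W)\ge|f|^2-2C'|\delta|\,|f|\,(|f|+|y_1|)+|\delta|\,|y_1|^2>0 .
\]

\emph{The case $a=0$.} Now $M=0$, so $\zeta^2=0$, and $A=\mat{a_1}00{A'}$ with $A'\overline{A'}=\delta^2$. In particular $A'\ne0$, since $n\ge2$. The polynomial $\tr(\zeta^4)$ vanishes to second order, with quadratic term $q(v)=2\tr(\zeta v\zeta v)$. Let $\cW$ consist of the elements of $\fc(\zeta)$ of the form
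\[
W=\zeta v\zeta-c\zeta=\zeta(v\zeta+\zeta v-c)\qquad(v\in\fp,\ c\in\CC).
\]
They have the shape considered above, with $f=a_1y$. By~\eqref{eq:identity}, $\frac12\cH(W)\ge a_1(a_1+2\delta)|y|^2\ge0$, and $\cH(W)=0$ forces $f=0$.

Choose $u\perp e$ with ${}^{\mathrm t}uAu\ne0$, and let $v\in\fp^-$ have the block $e\,{}^{\mathrm t}u+u\,{}^{\mathrm t}e$. Then $v\in\zeta^\perp$ and $q(v)=4a_1\,{}^{\mathrm t}uAu\ne0$, while $\tr(Wv)=2\,{}^{\mathrm t}uf$ vanishes if $\cH(W)=0$. Thus $\zeta$ is good.
\end{proof}

\section{Growth at the cusps}\label{sec:growth}

\subsection{Extension across horospheres}
We now prove the analogue of~\eqref{eq:model}.

\begin{proposition}\label{prop:extension}
Given $V$ and $\eta$, there are a compact set $\Omega\subset\{s\in S: b_\eta(s)<0\}$ and a constant $C$ with the following properties.
\begin{enumerate}
\item[(1)] If $\eta$ is not a multiple of $\eta_0$, or if $V$ satisfies condition~(2) of Theorem~\ref{thm:walls}, then all solutions satisfy $|F(1)|\le C\sup_\Omega|F|$.
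\item[(2)] If $\eta=\eta_0$, then all solutions of frequency $T$ satisfy $|F(1)|\le Ce^{C|T|}\sup_\Omega|F|$.
\end{enumerate}
\end{proposition}
\begin{proof}
In the first case, read $T=0$ in the estimates below. Let $m$ exceed the orders of the finitely many equations attached to~\eqref{eq:list}, and normalize $F$ to have $C^m$-norm at most $1$ on $\mathcal B$. We claim that there are $c,R>0$, independent of $F$ and $T$, such that
\begin{equation}\label{eq:fbi}
\Big|\int\chi(x)F(t,x)\,e^{-i\xi\cdot x-|\xi||x-x_0|^2/2}\,dx\Big|\le e^{-c|\xi|}
\end{equation}
for $-c\le t\le0$, $|x_0|\le c$, and $|\xi|\ge R(1+|T|)$.

Otherwise we find a sequence of counterexamples with $c\to0$ and $R\to\infty$. With $h=1/|\xi|$ we have $hT\to0$, and we may assume that $h\xi\to\xi_0\ne0$. The resulting sequence of solutions is tempered, but not negligible at~$\xi_0$. By Lemma~\ref{la:good} and Proposition~\ref{prop:zero}, we must be in the second case with $\xi_0(X_0)\ne0$. But $X_0$ is then central in $\fs^0$, and $F$ depends on the corresponding coordinate $\tau$ only through the factor $e^{iT\tau}$. The Gaussian integral over $\tau$ shows that the sequence is negligible wherever $\xi_0(X_0)\ne\lim hT$. This proves the claim.

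After multiplying the right side of~\eqref{eq:fbi} by $Ce^{C|T|}$, the inequality holds for all $\xi$. Interpolation in $t$ gives the same bound, with a smaller $c$, for $\partial_t^jF(0,\cdot\,)$ with $j<m$. Exponential decay of the integrals~\eqref{eq:fbi} for $x_0$ near $0$ is the Bros--Iagolnitzer criterion for analyticity at~$0$; see~\cite[\S6]{Sjo82}. By its proof, or by the closed graph theorem, the Cauchy data of $F$ extend holomorphically to a fixed neighborhood of $0$, where they are bounded by $Ce^{C|T|}$. As $F$ is analytic, the Cauchy--Kovalevskaya theorem for $P_1$ bounds $F$ by $Ce^{C|T|}$ on a fixed neighborhood of $1$ in~$S$.

This neighborhood contains a point $s$ with $b(s)>0$. Apply the result to $F(s^{-1}\,\cdot\,)$, whose frequency is a fixed multiple of $T$. By interior elliptic estimates, the $C^m$-norm of $F$ on $s^{-1}\mathcal B$ is bounded in terms of its supremum on a compact neighborhood $\Omega\subset\{b<0\}$.
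\end{proof}

\subsection{Fourier--Jacobi terms}
If there are no walls, then the exponential loss in the Klingen direction becomes an exponential gain.

\begin{proposition}\label{prop:klingen}
Assume that $\rL$ and $\rR$ are injective on $V$, and let $\eta=\eta_0$. There are a compact set $\Omega\subset\{b<0\}$ and $c,C>0$ such that all solutions of frequency $T$ satisfy
\[
|F(1)|\le Ce^{-c|T|}\sup\nolimits_\Omega|F| .
\]
\end{proposition}
\begin{proof}
Suppose not. Then there are compact sets $\Omega_j$ whose interiors exhaust $\{b<0\}$, and solutions $F_j$ of frequency $T_j$, such that $\sup_{\Omega_j}|F_j|\le1$ and $|F_j(1)|\ge je^{-|T_j|/j}$. By Proposition~\ref{prop:extension}(2), $h=1/|T_j|$ tends to $0$. We may assume that all $T_j$ have the same sign. For a sequence of functions $f_j$ on $S$ put
\[
[f](s)=\sup_{s_j\to s}\ \limsup_{j\to\infty}\ h\log|f_j(s_j)| .
\]
Then $[F]\le0$ on $\{b<0\}$ and $[F](1)\ge0$.

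Fix a compact neighborhood $U$ of $1$ on which $|b|\le\frac12$. The translate $F_j(s\,\cdot\,)$ has frequency $T_je^{b(s)}$. Applying Proposition~\ref{prop:extension}(2) a bounded number of times shows that $[F]$ is bounded above on $\{b\le2\}$. Applying~\eqref{eq:analytic} at $s\exp(i\tau X_0)$, with a small real $\tau$ of suitable sign, shows that $[F]\le-c_1<0$ on $\{-5\le b\le-1\}$.

\emph{Changing the weight.} Let $\epsilon>0$ be small, $N=\lfloor\epsilon/h\rfloor$, and $\widetilde F_j=F_j^{[N]}$. We choose $\rD$ such that $\delta=\pm\epsilon$ has the sign that Proposition~\ref{prop:small} attaches to the sign of~$T_j$. By Proposition~\ref{prop:twist} there is $C_1$, independent of $\epsilon$, such that
\[
[\widetilde F]\le-c_1+C_1\epsilon\ \text{ on }\{-4\le b\le-2\},\qquad
\sup\nolimits_U[\widetilde F]\ge-C_1\epsilon .
\]
Moreover, the supremum $\mu$ of $[\widetilde F]$ on $\{-4\le b\le1\}$ is finite. If $2C_1\epsilon<c_1$, then it is approached at points $s_k$ with $-2\le b(s_k)\le1$.

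Choose indices $j_k$ that increase sufficiently fast and along which the value $[\widetilde F](s_k)$ is attained up to $1/k$ at a point tending to $s_k$. Set $u_k=e^{-\mu/h}\widetilde F_{j_k}(s_k\,\cdot\,)$. For a small box $\mathcal B$ we then have
\begin{equation}\label{eq:touch}
[u]\le0\ \text{ on }\mathcal B,\qquad[u](1)=0 .
\end{equation}
By~\eqref{eq:analytic}, $u$ is holomorphic and bounded by $e^{C/h}$ on a fixed complex neighborhood of $\mathcal B$. The two-constants theorem and Cauchy's estimates show that $u$ is tempered. After passing to a subsequence, $h$ times the frequency of $u$ tends to a number $T_0$ with $|T_0|\ge e^{-2}$.

\emph{Negligibility.} If $\xi_0(X_0)\ne T_0$, then $u$ is negligible at $\xi_0$, as in the previous proof. If $\xi_0(X_0)=T_0$ and $\epsilon$ is small, then the associated $\xi\in\fp_\RR$ is bounded away from $0$. Hence $\xi_0$ corresponds to a covector of weight $\delta$ with $\beta\ge c_2$, where $c_2>0$ does not depend on $\epsilon$. We require $\epsilon\le c_2\delta_0$. Then this covector is good by Proposition~\ref{prop:small}. By Lemma~\ref{la:good}, $u$ is therefore negligible at every $\xi_0\in\RR^d$.

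\emph{Fourier inversion.} For $t\le0$ and $x_0$ near $0$, put $v(x)=\chi(x)u(t,x)e^{-|x-x_0|^2/2h}$ and $\widehat v(\xi)=\int v(x)e^{-i\xi\cdot x/h}dx$. We may take a cutoff that depends on $h$, equals $1$ on a fixed neighborhood of $0$, and satisfies $|\partial^\gamma\chi|\le(C/h)^{|\gamma|}$ for $|\gamma|\le1/h$. Cauchy's estimates and integration by parts then give
\[
|\widehat v(\xi)|\le e^{C/h}(C/|\xi|)^{\lfloor1/h\rfloor}.
\]
Thus the integral of $|\widehat v|$ over the complement of a large fixed ball is exponentially small. On that ball $\widehat v$ is exponentially small by negligibility and compactness, provided that $(t,x_0)$ is close enough to~$0$. Hence $u(t,x_0)=v(x_0)=O(e^{-c/h})$ for such $(t,x_0)$ with $t\le0$. The two-constants theorem in $t$ yields $[u](1)<0$, which contradicts~\eqref{eq:touch}.
\end{proof}

\subsection{Proof of the main theorems}
It remains to exhaust the modular variety by sets whose boundaries look like horospheres. We use a height of Harder--Narasimhan type; compare~\cite{Gra84}. Let $\alpha_1,\dots,\alpha_n$ be the simple roots, and let $\varrho\in\fa$ satisfy $\alpha_i(\varrho)=1$ for all~$i$. Put
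\[
\mathfrak S_c=\{s\in S:\alpha_i(H(s))\ge-c\text{ for all }i\}.
\]
By reduction theory, $G=\Sp_n(\ZZ)\mathfrak S_{c_0}K$ for some $c_0$. For $X\in\fa$ let $X^+$ be the nearest point of the closed positive chamber. Then $|X^+|$ is the maximum of $\langle\eta,X\rangle$ over all dominant $\eta$ with $|\eta|\le1$.

\begin{lemma}\label{la:height}
Let $c\ge c_0$, and let $B$ be sufficiently large. There is a function $\hgt$ on $\Sp_n(\ZZ)\backslash G/K$ such that $\hgt(s)=|(H(s)-B\varrho)^+|$ for $s\in\mathfrak S_c$. On $\mathfrak S_c$ it differs from $|H(s)|$ by a bounded amount. If $s,s\omega\in\mathfrak S_c$ and $\hgt(s)>0$, then
\[
\hgt(s\omega)\le\hgt(s)+b_\eta(\omega)+\frac{|H(\omega)|^2}{2\hgt(s)},
\qquad\text{where }\eta=\frac{(H(s)-B\varrho)^+}{\hgt(s)} .
\]
\end{lemma}
\begin{proof}
Let $a_1,\dots,a_n$ be the first diagonal entries of $s\in\mathfrak S_c$. The successive minima of $s^{-1}\ZZ^{2n}$ are comparable to $a_1^{-1},\dots,a_n^{-1},a_n,\dots,a_1$, with constants that depend only on $c$ and $n$. If $\alpha_i(H(s))$ is large, then there is a large gap after the $i$th minimum, and the primitive sublattice spanned by the first $i$ minima has covolume $(a_1\cdots a_i)^{-1}$. So if $s'\in\mathfrak S_c$ lies in the same double coset as $s$, and if $\alpha_i(H(s))>B$, then the $i$th fundamental weight takes the same value at $H(s)$ and $H(s')$.

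Put $X=H(s)-B\varrho$. Then $X^+-X$ is a nonnegative combination of the simple roots that vanish at $X^+$. Distinct simple roots have nonpositive inner product, so $\alpha_i(X^+)>0$ implies $\alpha_i(X)>0$. Consequently,
\[
|X^+|^2=\langle X^+,X\rangle=\langle X^+,H(s')-B\varrho\rangle\le|X^+|\,|(H(s')-B\varrho)^+| .
\]
By symmetry, $\hgt$ is well-defined. The second assertion holds because $H(s)+c\varrho$ is dominant. Finally, $|(X+H(\omega))^+|\le|X^++H(\omega)|$, which gives the stated inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:walls}]
We may assume that $\Gamma$ is normal of finite index in $\Sp_n(\ZZ)$. It contains $\exp(\ell X_0)$ for some $\ell>0$. The inclusion $F:V\to C^\infty(G)$ is a solution, and
\[
m(g)=\max_{\gamma\in\Gamma\backslash\Sp_n(\ZZ)}|F(\gamma g)|
\]
is a continuous function on $\Sp_n(\ZZ)\backslash G/K$. We claim that for each dominant $\eta\ne0$ there are a compact set $\Omega_\eta\subset\{b_\eta<0\}$ and a constant $C_\eta$ such that
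\begin{equation}\label{eq:step}
m(s)\le C_\eta\sup\nolimits_{s\Omega_\eta}m\qquad(s\in\mathfrak S_{c_0}).
\end{equation}
This follows from Proposition~\ref{prop:extension}(1), unless we are in case~(1) of the theorem and $\eta$ is a multiple of~$\eta_0$. In that case Proposition~\ref{prop:klingen} applies by Lemma~\ref{la:walls}. The solution $F(\gamma s\,\cdot\,)$ has period $\ell/y$ along $X_0$, where $y=\exp(b_{\eta_0}(s))$ is bounded below on $\mathfrak S_{c_0}$. The terms of its Fourier series are solutions of frequency $2\pi jy/\ell$ with $j\in\ZZ$. On $\Omega$ they are bounded by the supremum of $|F(\gamma s\,\cdot\,)|$ over $\exp([0,\ell/y]X_0)\Omega$, which lies in a fixed compact subset of $\{b_{\eta_0}<0\}$. Summing the estimate of Proposition~\ref{prop:klingen} over $j$ proves~\eqref{eq:step}.

The set $\Omega_\eta$ also serves for all directions near $\eta$. By compactness there are a compact set $\Omega\subset S$, $\epsilon>0$, and $C\ge1$ such that
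\[
m(s)\le C\sup\{m(s\omega):\omega\in\Omega,\ b_\eta(\omega)\le-2\epsilon\}
\]
for all $s\in\mathfrak S_{c_0}$ and all dominant unit vectors~$\eta$. Choose $c\ge c_0$ with $\mathfrak S_{c_0}\Omega\subseteq\mathfrak S_c$, and let $\hgt$ be as in Lemma~\ref{la:height}. Its sublevel sets are relatively compact, so $M(R)=\sup\{m(g):\hgt(g)\le R\}$ is finite.

Taking $\eta$ as in Lemma~\ref{la:height}, we find that $M(R)\le CM(R-\epsilon)$ for all large $R$. Hence $m\le C'e^{C'\hgt}$ for some $C'$. The successive minima of $g^{-1}\ZZ^{2n}$ lie between $\|g\|^{-1}$ and $\|g\|$, so $e^{\hgt(g)}$ is bounded by a constant times a power of $\|g\|$. Thus $f$ has moderate growth.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{la:integral} and~\ref{la:walls}, the module generated by $f$ satisfies condition~(1) of Theorem~\ref{thm:walls}.
\end{proof}

\end{document}
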